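\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\Lhat}{\hat{\mathcal{L}}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\tO}{\tilde O}
\newcommand{\CP}{C_{\mathrm P}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Asm}{Assumption}

\title{Sampling and volume computation for convex bodies via lifting and a separation oracle}
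\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many calls to a separation oracle are needed to sample from a near-isotropic convex body in $\R^n$, given a warm start. The answer is $n$, whereas earlier algorithms use order $n^2$. The sampler is a bouncy particle process that is reflected in whichever hyperplanes the oracle returns. We treat it as a second-order lift and prove a flow Poincar\'e inequality with a small remainder, without any regularity assumption on the body or the oracle. As an application, the volume of an arbitrary convex body can be computed to relative error $\varepsilon$ with $\tO(n^{9/4}/\varepsilon+n^2/\varepsilon^2)$ oracle calls. The best previous exponent known to us is $7/2$.
\end{abstract}

\section{Introduction}

A separation oracle for a convex body $K\subset\R^n$ decides whether a point belongs to $K$ and, if it does not, returns a separating hyperplane. Sampling from $K$ and estimating its volume with few oracle calls have been central problems in randomised algorithms since the work of Dyer, Frieze and Kannan \cite{DFK91,KLS97,LV06}. Suppose that $K$ contains a ball of radius $r$ and that its uniform distribution has Poincar\'e constant $\sigma^2$. Then one sample from a warm start costs $\tO(n^2\sigma^2/r^2)$ queries \cite{KLS97,KVZ24}, which is $\tO(n^2)$ for isotropic bodies \cite{Kla23}. The volume costs $\tO(n^3/\varepsilon^2)$ queries for well-rounded bodies \cite{CV18} and $\tO(n^{7/2}+n^3/\varepsilon^2)$ in general \cite{JLLV21,KV25}. These are the best bounds known to us. They use only the yes/no part of the oracle's answer, and the underlying random walks are diffusive. The question we address is whether the hyperplanes can be used to beat the quadratic cost of a sample.

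The natural way to use them is to reflect a particle, as in the billiard walk of Polyak and Gryazina \cite{PG14}. Eberle and L\"orler introduced second-order lifts \cite{EL24} and showed that, in a smooth convex domain, the exact billiard flow with velocity refreshments relaxes in time $O(\sigma)$ \cite{EL24b}. This is the closest earlier result, but it does not give an oracle algorithm. The oracle reveals neither the exact point of impact nor the normal there, and errors in a billiard trajectory can be amplified at every reflection. The bouncy particle sampler \cite{PdW12,BVD18} can be simulated exactly for smooth potentials. However, the rate proved for it by Lu and Wang \cite{LW22}, on which the query bounds of \cite{LL26} rest, loses a factor $\sqrt n$. Lifts have also been used recently to analyse Hit-and-Run \cite{LO26}.

\medskip

We build on the method of Eberle, Guillin, Hahn, L\"orler and Michel \cite{EGHLM25}, which develops the variational approach of \cite{AAMN24,CLW23}. It replaces the Poincar\'e inequality by a \emph{flow Poincar\'e inequality}, integrated in time along the semigroup. That inequality is proved with test functions supplied by a divergence lemma for the reversible process being lifted. We do not try to approximate a billiard trajectory. Instead, we replace the boundary of $K$ by a steep wall and reflect the particle in the oracle's own hyperplanes. After adding a correction that almost never acts, the process is exactly stationary and is a second-order lift. For it we prove
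\[
\int_0^1\|\hat P_tf\|_2^2\diff t\ \le\ C\int_0^1\langle \hat P_tf,-\Lhat\hat P_tf\rangle\diff t+C\zeta^2\|f\|_\infty^2
\]
for centred $f$, with time measured in units of $\sigma$ and a universal constant $C$. All terms caused by the wall, including the one responsible for the factor $\sqrt n$, go into the remainder $\zeta$. A steeper wall makes $\zeta$ smaller at only logarithmic cost in queries.

This has two consequences. First, a sample from a warm start costs
\[
\tO\big(\sigma\,|\partial K|/|K|\big)\ \le\ \tO(n\sigma/r)
\]
queries, the square root of the previous bound (Theorem~\ref{thm:sampling}). For near-isotropic bodies this is $\tO(n)$, and $\Omega(n/\log n)$ queries are necessary (Theorem~\ref{thm:lower}). Second, combining the sampler with a new rounding schedule, we compute the volume of any convex body with $\tO(n^{9/4}/\varepsilon+n^2/\varepsilon^2)$ queries (Theorem~\ref{thm:volume}). We do not claim that $9/4$ is optimal, and we obtain no improvement when only membership queries are available.

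\medskip

Section~\ref{sec:lift} constructs the lift, and Section~\ref{sec:conv} proves its convergence. Section~\ref{sec:sampling} turns it into an algorithm and proves the lower bound. Section~\ref{sec:volume} treats the volume.

\section{A second-order lift driven by the oracle}\label{sec:lift}

\subsection{Setting and standard facts}

Throughout, $n\ge2$, $B$ is the Euclidean unit ball, and $C,c>0$ are universal constants that may change from line to line. A \emph{separation oracle} for $K$ reports whether $x\in K$. For $x\notin K$ it also returns a unit vector $a(x)$ with
\begin{equation}\label{eq:oracle}
a(x)\cdot y\le a(x)\cdot x\qquad\text{for all }y\in K .
\end{equation}
The map $a$ is an arbitrary fixed Borel function. We work with exact real arithmetic and count only oracle calls.

Let $\pi$ be the uniform distribution on $K$ and $S_K=|\partial K|/|K|$ the ratio of surface area to volume. If $r$ is the inradius of $K$, then $1/r\le S_K\le n/r$. We write $\CP(\mu)$ for the least constant in $\Var_\mu f\le\CP(\mu)\int|\nabla f|^2\diff\mu$. The following results are used.
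\begin{enumerate}[(F1)]
\item If $\pi$ is centred with identity covariance, then $B\subset K\subset(n+1)B$ \cite{KLS95}.
\item For log-concave $\mu$ on $\R^n$, $\|\Cov\mu\|\le\CP(\mu)\le C\log n\,\|\Cov\mu\|$ \cite{Kla23}.
\item Two log-concave probability measures at total variation distance at most $1/2$ have Poincar\'e constants within a universal factor of each other \cite{Mil09}.
\item If $Z$ is log-concave, then $\mathbb P\big(|Z|^2>Ct^2\,\mathbb E|Z|^2\big)\le e^{-t}$ for $t\ge1$ \cite{Bor74}.
\item If $M_1,\dots,M_j$ are i.i.d.\ $n\times n$ matrices with $0\preceq M_i\preceq DI$, $D\ge1$ and $\|\mathbb EM_1\|\le2$, then $\|\frac1j\sum_iM_i-\mathbb EM_1\|\le\frac14$ with probability at least $1-2ne^{-cj/D}$ \cite{Tro12}.
\end{enumerate}

Until the end of Section~\ref{sec:conv} we use the following normalisation. Here $S$ is a bound on the surface ratio and $\lambda$ is the steepness of the wall.

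\begin{Asm}\label{asm}
We have $\CP(\pi)\le1$, $S\ge\max(1,S_K)$ and $\lambda\ge4S$.
\end{Asm}

\subsection{The process}

Let $\varphi=\dist(\cdot,K)$, $U=\lambda\varphi$ and $\mu\propto e^{-U}\diff x$. The potential $U$ is convex and Lipschitz. Outside $K$, the gradient $\nu=\nabla\varphi$ is a unit vector. We split the force as
\[
\nabla U=b+q,\qquad b=\lambda a\,1_{K^c},\qquad q=\lambda(\nu-a)1_{K^c}.
\]
The oracle gives access to $b$, while $q$ is used only in the analysis. Let $\kappa$ be the uniform distribution on the sphere of radius $\sqrt n$, let $\hat\mu=\mu\otimes\kappa$, and let $\Pi$ denote averaging in $v$ with respect to $\kappa$. For $F\neq0$ put $\hat F=F/|F|$ and $R_Fv=v-2(v\cdot\hat F)\hat F$.

\begin{Def}[Oracle process]\label{def:process}
The position moves with velocity $v$. For each $F\in\{b,q\}$, the velocity jumps to $R_{F(x)}v$ at rate $(v\cdot F(x))_+$. At rate $1$ it is redrawn from $\kappa$. The generator is
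\[
\Lhat f=v\cdot\nabla_xf+\sum_{F\in\{b,q\}}(v\cdot F)_+(f\circ R_F-f)+(\Pi f-f).
\]
\end{Def}

Splitting a force between several reflection channels is a familiar device \cite{MKK14,BVD18}. Since $U$ is Lipschitz and $|v|$ is fixed, free transport is a strongly continuous group on $L^2(\hat\mu)$. The other terms of $\Lhat$ are bounded operators. Thus the transition semigroup $(\hat P_t)$ is strongly continuous on $L^2(\hat\mu)$, even though $a$ is only measurable. The adjoint of $v\cdot\nabla_x$ is $-v\cdot\nabla_x+v\cdot\nabla U$, and $v\cdot R_FF=-v\cdot F$. It follows that
\begin{equation}\label{eq:adjoint}
\Lhat^*f=-v\cdot\nabla_xf+\sum_{F\in\{b,q\}}(v\cdot F)_-(f\circ R_F-f)+(\Pi f-f),
\end{equation}
on a domain containing every $f\in L^2(\hat\mu)$ with $\nabla_xf\in L^2(\hat\mu)$. In particular $\hat\mu$ is invariant. Adding the two expressions gives
\begin{equation}\label{eq:diss}
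\langle f,-\Lhat f\rangle=\|f-\Pi f\|^2+\frac14\sum_F\int|v\cdot F|(f\circ R_F-f)^2\diff\hat\mu\ \ge\ \|f-\Pi f\|^2 .
\end{equation}

Let $\mL=\Delta-\nabla U\cdot\nabla$ on $L^2(\mu)$. For test functions $f,g$ of $x$ alone, we have $\langle\Lhat f,g\rangle=0$ and $\langle\Lhat f,\Lhat g\rangle=-\langle f,\mL g\rangle$. In the terminology of \cite{EL24,EGHLM25}, the oracle process is therefore a \emph{second-order lift} of the diffusion generated by $\frac12\mL$. Bochner's formula, applied to mollifications of the convex function $U$, gives
\begin{equation}\label{eq:bochner}
\|\nabla^2g\|_{L^2(\mu)}\le\|\mL g\|_{L^2(\mu)}
\end{equation}
for $g\in C_c^\infty$, with the Frobenius norm on the left. As $C_c^\infty$ is a core \cite{Wie85}, this holds for all $g\in\dom(\mL)$.

The next lemma contains all the geometry we need. Part (ii) says that every valid oracle returns nearly the true normal at most points of the wall. The proof is given in Section~\ref{ssec:wall}.

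\begin{Lem}[The wall]\label{lem:wall}
Under Assumption~\ref{asm}, the following hold.
\begin{enumerate}[(i)]
\item $\mu(K^c)\le2S/\lambda$ and $\CP(\mu)\le C$.
\item $\int|q|\diff\mu\le CnS(S/\lambda)^{1/3}$.
\item $\lambda\int_{K^c}w^2\diff\mu\le CnS\int(w^2+|\nabla w|^2)\diff\mu$ for all $w\in H^1(\mu)$.
\end{enumerate}
\end{Lem}

\section{Convergence to equilibrium}\label{sec:conv}

\subsection{A flow Poincar\'e inequality with remainder}

\begin{Thm}[Flow Poincar\'e inequality]\label{thm:FPI}
Let Assumption~\ref{asm} hold and put $\zeta^2=n^2S^2(S/\lambda)^{1/3}$. For every $f$ with $|f|\le1$ and $\hat\mu(f)=0$,
\[
\int_0^1\|\hat P_tf\|_{L^2(\hat\mu)}^2\diff t\ \le\ C\int_0^1\|\hat P_tf-\Pi\hat P_tf\|_{L^2(\hat\mu)}^2\diff t+C\zeta^2 .
\]
\end{Thm}

We postpone the proof to Section~\ref{ssec:FPIproof}.

\begin{Cor}\label{cor:decay}
For such $f$ and every integer $T\ge0$, we have $\|\hat P_Tf\|_{L^2(\hat\mu)}\le e^{-cT}+C\zeta$.
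\end{Cor}

\begin{proof}
By \eqref{eq:diss} and density, the norm of $\hat P_tf$ is non-increasing and
\[
2\int_0^1\|\hat P_tf-\Pi\hat P_tf\|^2\diff t\le\|f\|^2-\|\hat P_1f\|^2 .
\]
Theorem~\ref{thm:FPI} then gives $\|\hat P_1f\|^2\le\frac C{1+C}(\|f\|^2+\zeta^2)$. Since $\hat P_1f$ is again centred and bounded by $1$, this can be iterated.
\end{proof}

\begin{Rem}
Supremum-norm remainders are familiar from weak Poincar\'e inequalities \cite{RW01}, where they compensate for slow decay in the tails. Here the remainder removes a dependence on the dimension. The reflections produce the term $\nabla U\cdot\nabla g=\Delta g-\mL g$, which \eqref{eq:bochner} controls in $L^2$ only up to a factor $\sqrt n$. This term vanishes on $K$, so its $L^1$ norm is much smaller.
\end{Rem}

\subsection{Divergence lemma}

We need a version of the divergence lemma of \cite{CLW23,EL24b,EGHLM25} in which the spectrum need not be discrete. As constants do not matter here, a short proof is available. In this subsection and the next, norms and inner products include integration over $t\in[0,1]$.

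\begin{Lem}[Divergence lemma]\label{lem:div}
Let $u\in L^2([0,1];L^2(\mu))$ have $\mu$-mean zero for almost every $t$. There are $h$ and $g$, with $h,\nabla g\in H_0^1((0,1);L^2(\mu))$, such that
\[
\partial_th-\mL g=u\qquad\text{and}\qquad\|\mL g\|+\|\nabla h\|+\|\partial_t\nabla g\|\le C\|u\| .
\]
\end{Lem}

\begin{proof}
Let $A=(-\mL)^{1/2}$. For $j\ge1$, let $u_j$ be the component of $u$ in the spectral subspace of $A$ for the interval $(j-1,j]$. On that subspace $cj\le A\le j$, by Lemma~\ref{lem:wall}(i).

Divide $[0,1]$ into $j$ equal intervals $I$, and let $\chi_I$ be the symmetric tent function on $I$ with integral one. Set
\[
w_j(t)=\sum_I\chi_I(t)\int_Iu_j(s)\diff s,\qquad h_j(t)=\int_0^t(u_j-w_j)\diff s,\qquad g_j=A^{-2}w_j .
\]
All three functions vanish at the endpoints of every $I$, and $\partial_th_j-\mL g_j=u_j$. Cauchy--Schwarz on each interval gives
\[
\|w_j\|+j^{-1}\|\partial_tw_j\|+j\|h_j\|\le C\|u_j\| .
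\]
Hence $\|A^2g_j\|+\|Ah_j\|+\|A\partial_tg_j\|\le C\|u_j\|$. Sum over $j$ using orthogonality.
\end{proof}

\subsection{Proof of the flow Poincar\'e inequality}\label{ssec:FPIproof}

\begin{proof}[Proof of Theorem~\ref{thm:FPI}]
Write $f_t=\hat P_tf$ and $u=\Pi f_t$. Take $h,g$ from Lemma~\ref{lem:div}, and put $X=\nabla g$ and $G=h+v\cdot X$. By \eqref{eq:bochner} and Lemma~\ref{lem:wall}(i),
\begin{equation}\label{eq:X}
\|X\|+\|\nabla X\|\le C\|\mL g\|\le C\|u\| .
\end{equation}
Thus $G$ lies in $L^2([0,1];\dom(\Lhat^*))$ and vanishes at $t=0,1$, so that
\begin{equation}\label{eq:weak}
\langle f_t,\partial_tG+\Lhat^*G\rangle=0 .
\end{equation}
We have $(v\cdot F)_-(G\circ R_F-G)=2(v\cdot\hat F)_-^2\,F\cdot X$. Using \eqref{eq:adjoint}, $b+q=\nabla U$ and $\partial_th-\mL g=u$, we obtain
\[
\partial_tG+\Lhat^*G=u+\Psi+\Omega,
\]
where
\begin{align*}
\Psi&=v\cdot(\partial_tX-\nabla h-X)-(v\cdot\nabla^2g\,v-\Delta g),\\
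\Omega&=\sum_{F\in\{b,q\}}\big(2(v\cdot\hat F)_-^2-1\big)\,F\cdot X .
\end{align*}

We first bound $\Psi$. For a symmetric matrix $M$,
\[
\Var_\kappa(v\cdot Mv)=\tfrac{2n}{n+2}\big(\|M\|_F^2-\tfrac1n(\tr M)^2\big)\le2\|M\|_F^2 .
\]
Hence $\Pi\Psi=0$ and $\|\Psi\|\le C\|u\|$.

The term $\Omega$ is bounded in $L^1$. The $\kappa$-mean of $2(v\cdot\hat F)_-^2$ is one, and $b=\nabla U-q$. Therefore
\[
\|\Omega\|_1\le2\|\nabla U\cdot X\|_1+4\big\||q||X|\big\|_1 .
\]
The function $\nabla U\cdot X=\Delta g-\mL g$ vanishes on $K$, so
\[
\|\nabla U\cdot X\|_1\le\mu(K^c)^{1/2}(\sqrt n+1)\|\mL g\|\le C\zeta\|u\| .
\]
Next, $|q|\le2\lambda1_{K^c}$. Lemma~\ref{lem:wall}(ii), part (iii) applied to each component of $X$, and \eqref{eq:X} give
\[
\big\||q||X|\big\|_1\le\|q\|_1^{1/2}\big(2\lambda\|1_{K^c}X\|^2\big)^{1/2}\le C\zeta\|u\| .
\]

Since $|f_t|\le1$, equation \eqref{eq:weak} now yields
\[
\|u\|^2=-\langle f_t-u,\Psi\rangle-\langle f_t,\Omega\rangle\le C\|u\|\big(\|f_t-u\|+\zeta\big).
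\]
The claim follows from $\|f_t\|^2=\|u\|^2+\|f_t-u\|^2$.
\end{proof}

\subsection{Proof of the wall estimates}\label{ssec:wall}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
(i) By the Brunn--Minkowski inequality, $t\mapsto|K+tB|^{1/n}$ is concave. Hence $|K+tB|\le|K|e^{tS_K}$, and for $\beta>S_K$,
\begin{equation}\label{eq:steiner}
\frac1{|K|}\int_{K^c}e^{-\beta\varphi}\diff x\le\int_0^\infty\beta e^{-\beta t}(e^{tS_K}-1)\diff t=\frac{S_K}{\beta-S_K}.
\end{equation}
The normalising constant of $\mu$ is at least $|K|$, so $\mu(K^c)\le2S/\lambda\le\frac12$. Since $\pi=\mu(\cdot\mid K)$, (F3) bounds $\CP(\mu)$.

(ii) Let $r\ge1/S$ be the inradius and $0<\tau<1/S$. Let $\Gamma$ be the set of $y\in\partial K$ that lie on a ball of radius $\tau$ contained in $K$. We first recall a rolling-ball estimate, see \cite{SW90}.

The inner parallel body $K'=\{z:z+\tau B\subset K\}$ contains a translate of $(1-\tau/r)K$. Every $z\in\partial K'$ is at distance $\tau$ from some $y\in\Gamma$, and is the point of $K'$ nearest to that $y$. Projection onto a convex set is $1$-Lipschitz, so
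\[
|\Gamma|\ge|\partial K'|\ge(1-n\tau S)|\partial K| .
\]

Let $W$ consist of the points outside $K$ whose nearest point in $K$ belongs to $\Gamma$. Each level set $W\cap\{\varphi=t\}$ projects onto $\Gamma$, and so has area at least $|\Gamma|$. The coarea formula gives $\int_We^{-U}\diff x\ge|\Gamma|/\lambda$. Subtracting this from \eqref{eq:steiner}, we get
\[
\lambda\mu(K^c\setminus W)\le\frac{\lambda S_K}{\lambda-S_K}-(1-n\tau S)S_K\le\frac{2S^2}\lambda+n\tau S^2 .
\]

Now let $x=y+\varphi(x)\nu\in W$ with $y\in\Gamma$. The ball of radius $\tau$ through $y$ has centre $y-\tau\nu$. Hence $y-\tau\nu+\tau a(x)\in K$, and \eqref{eq:oracle} gives $\tau(1-a\cdot\nu)\le\varphi$. This means that $|a-\nu|^2\le2\varphi/\tau$ on $W$.

Using $\varphi e^{-\lambda\varphi}\le\frac2\lambda e^{-\lambda\varphi/2}$ and \eqref{eq:steiner}, we have $\int\varphi\diff\mu\le8S/\lambda^2$. By Cauchy--Schwarz and (i), $\int_W|q|\diff\mu\le CS/\sqrt{\tau\lambda}$. Altogether,
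\[
\int|q|\diff\mu\le C\Big(\frac{S^2}\lambda+n\tau S^2+\frac S{\sqrt{\tau\lambda}}\Big),
\]
and we choose $\tau=\lambda^{-1/3}S^{-2/3}$.

(iii) Place the centre of an inscribed ball of radius $r$ at the origin. By (F1) and (F2), the diameter $D$ of $K$ is at most $2(n+1)$. The vector field $Y(x)=x/\max(1,|x|/D)$ satisfies $|Y|\le D$ and $\operatorname{div}Y\le n$. Outside $K$ we have $x\cdot\nu\ge r+\varphi$ and $|x|\le D+\varphi$, whence $Y\cdot\nu\ge r$. Integration by parts gives
\[
\lambda r\int_{K^c}w^2\diff\mu\le\int(Y\cdot\nabla U)w^2\diff\mu\le\int\big(nw^2+2D|w||\nabla w|\big)\diff\mu .
\]
The claim follows since $1/r\le S$.
\end{proof}

\section{Sampling with a separation oracle}\label{sec:sampling}

A Markov kernel $Q$ on $K$ has \emph{accuracy $\eta$} for $\pi$ if
\begin{equation}\label{eq:acc}
\int|Qg-\pi(g)|\diff\pi\le\eta\qquad\text{for all measurable }g\colon K\to[0,1].
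\end{equation}
An initial law bounded by $M\pi$ is called $M$-warm. By \eqref{eq:acc}, it is mapped to within $M\eta$ of $\pi$ in total variation. Conversely, if $Q$ maps every $2$-warm law to within $\eta$ of $\pi$, then it has accuracy $3\eta$. To see this, start from $\pi$, and from $\pi$ conditioned on the larger of the sets $\{Qg>\pi(g)\}$ and $\{Qg\le\pi(g)\}$.

\subsection{The upper bound}

\begin{Thm}[Sampling]\label{thm:sampling}
Let $K\subset\R^n$ be given by a separation oracle, together with numbers $\sigma,S$ such that $\CP(\pi)\le\sigma^2$, $S_K\le S$ and $\sigma S\ge1$. For $\eta\in(0,\frac12)$, there is an algorithm whose transition kernel has accuracy $\eta$ for $\pi$ and which, started from $\pi$, makes on average
\[
O\big(\sigma S\log^3(n\sigma S/\eta)\big)
\]
queries. From an $M$-warm start the expected number is at most $M$ times as large.
\end{Thm}

If $K$ contains a ball of radius $r$, we may take $S=n/r$. If $cI\preceq\Cov\pi\preceq CI$, then (F1) and (F2) give $\sigma S=O(n\sqrt{\log n})$.

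\begin{proof}
By scaling, assume $\sigma=1$. It suffices to reach accuracy $C\eta$. Set
\[
\lambda=(nS/\eta)^7,\qquad\ell=\log\lambda,\qquad\Lambda=\lambda\ell,\qquad T=\lceil C\log(1/\eta)\rceil .
\]
Then $\zeta\le\eta$ and $\int|q|\diff\mu\le C\eta^2$.

\textit{The algorithm.} Start at the given point with $v\sim\kappa$, and move in straight lines until time $T$. Redraw $v$ at the times of a Poisson process of rate $1$. At the times of an independent Poisson process of rate $\Lambda$, called proposals, do nothing if $x\in K$. If $x\notin K$, replace $v$ by $R_{a(x)}v$ with probability $\min\{1,(v\cdot a(x))_+/\ell\}$.

Abort if there are more than $2\Lambda T$ proposals in total, or as soon as more than $J=ST\ell/\eta$ of them have fallen outside $K$. Return the final position, unless the run was aborted or ended outside $K$. In those cases, return the starting point.

\textit{Skipping proposals.} Process the proposals in order. Suppose that a query finds a proposal inside $K$. Extend the current straight line to the next refreshment, or to time $T$. By convexity, the subsequent proposals on this segment that lie in $K$ form an initial block. The first one outside $K$, if there is one, is found by bisection with $O(\ell)$ queries. Each bisection ends at a proposal outside $K$, at a refreshment, or at time $T$. The total number of queries is therefore
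\begin{equation}\label{eq:count}
O\big(\ell\,(1+N_{\mathrm{out}}+N_{\mathrm{ref}})\big),
\end{equation}
where $N_{\mathrm{out}}$ counts the proposals outside $K$ and $N_{\mathrm{ref}}$ the refreshments.

\textit{Comparison with the oracle process.} Apart from aborting, the algorithm reflects in $b$ at rate $\min\{(v\cdot b)_+,\Lambda\}$. The oracle process is obtained by adding events at rate $(v\cdot b-\Lambda)_++(v\cdot q)_+$. Couple the two until the first such event. The initial law $\pi\otimes\kappa$ is at most $2\hat\mu$, and $\hat\mu$ is invariant for the oracle process. Moreover, $v\cdot a$ is sub-Gaussian with parameter one under $\kappa$. The coupling therefore fails with probability at most
\[
2T\Big(\lambda\mu(K^c)e^{-\ell^2/2}+\int|q|\diff\mu\Big)\le C\eta .
\]

Along the oracle process, the expected number of proposals outside $K$ is at most $2\Lambda T\mu(K^c)\le4ST\ell$. By Markov's inequality and the Poisson tail bound, the algorithm aborts with probability at most $C\eta$. Furthermore,
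\[
\mathbb EN_{\mathrm{out}}\le4ST\ell+C\eta(J+1)\le CST\ell .
\]
With \eqref{eq:count}, this proves the bound on the number of queries.

Finally, extend $g\colon K\to[0,1]$ by zero and apply Corollary~\ref{cor:decay} to $g-\mu(g)$. This gives $\|\hat P_Tg-\mu(g)\|_{L^2(\hat\mu)}\le C\eta$. Together with the coupling and $\mu(K^c)\le C\eta$, it yields \eqref{eq:acc} with $C\eta$.
\end{proof}

\subsection{The lower bound}

\begin{Thm}[Optimality]\label{thm:lower}
There are $\eta_0,c>0$ with the following property. Suppose that an algorithm has accuracy $\eta_0$ on all boxes $K_\theta=\prod_i[-1,\theta_i]$, $\theta\in\{1,3\}^n$, without knowing $\theta$. Then for some box and some separation oracle it makes at least $cn/\log n$ queries on average when started from $\pi$.
\end{Thm}

These boxes satisfy $\frac13I\preceq\Cov\pi\preceq\frac43I$. So Theorem~\ref{thm:sampling} is optimal for near-isotropic bodies, up to logarithmic factors.

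\begin{proof}
Let the oracle return the normal of the first violated constraint, so that it has $2n+1$ possible answers. Choose $\theta$ uniformly, let $X$ be uniform on $K_\theta$, and let $Y$ be the output. Put $Z_i=1_{\{Y_i>1\}}$.

Given $X$, the $\theta_i$ are independent. On the event $\{X_i\le1\}$, which has probability $3/4$, we have $\mathbb P(\theta_i=3\mid X)=1/3$. By \eqref{eq:acc}, $\mathbb P(Z_i=1\mid X,\theta)$ is on average within $\eta_0$ of $\frac12 1_{\{\theta_i=3\}}$. If the two were equal, the mutual information $I(\theta_i;Z_i\mid X)$ would be a positive universal constant. Mutual information is uniformly continuous on laws of two bits, so $I(\theta_i;Z_i\mid X)\ge c$ for small $\eta_0$. Conditional independence then gives
\[
I(\theta;Y\mid X)\ge\sum_iI(\theta_i;Z_i\mid X)\ge cn .
\]

Given $X$ and the internal randomness, $Y$ is determined by the sequence of answers, and the possible sequences form a prefix-free set. By Kraft's inequality, the conditional entropy of this sequence is at most $\log(2n+1)$ times its expected length. This entropy bounds $I(\theta;Y\mid X)$ from above.
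\end{proof}

\section{Volume computation}\label{sec:volume}

In this section, $\tO$ hides powers of $\log(nR/\varepsilon)$.

\begin{Thm}[Volume and rounding]\label{thm:volume}
Let $K$ be given by a separation oracle, with $B\subset K\subset RB$, and let $\varepsilon\in(0,\frac12)$. There is an algorithm that makes
\[
\tO\big(n^{9/4}/\varepsilon+n^2/\varepsilon^2\big)
\]
queries and, with probability at least $9/10$, returns a number $V$ and a matrix $H$ with $\big|V-|K|\big|\le\varepsilon|K|$ and $\frac14H\preceq\Cov\pi\preceq4H$.
\end{Thm}

We anneal through $\tO(\sqrt n)$ distributions, following \cite{LV06,CV18}, and round along the way, as in \cite{JLLV21,KV25}. Estimating the covariance afresh in every phase would cost $\tO(n^{5/2})$ queries. We do better because the covariance moves slowly in Frobenius norm. Most phases therefore need only a low-rank correction, which we obtain by ridge leverage score sampling, in the spirit of \cite{AM15}. The lift is essential here: an imperfect rounding, with covariance of norm $u$, increases the cost of a sample only by a factor $\sqrt u$.

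\subsection{The annealing path}

Set $\ell=C_0\log(nR/\varepsilon)$ with a large universal constant $C_0$, and let
\[
k=10n+\lceil\ell^2\rceil,\qquad N=n+k,\qquad\eta=e^{-\ell} .
\]
We call a quantity \emph{negligible} if it is at most $(N/\varepsilon)^Ce^{-c\ell}$, with $C,c$ independent of $C_0$. A sum of polynomially many negligible terms is negligible, and is as small as we need once $C_0$ is large.

Let $s_p=(1+\delta)^p$ with $\delta=1/(\ell\sqrt k)$. Let $m=\tO(\sqrt N)$ be the first index with $s_m^2\ge10kR^2/\varepsilon$. The convex bodies
\[
K_p=\{(x,y)\in K\times\R^k:|x|^2+|y|^2\le s_p^2\}\subset\R^N
\]
increase with $p$. The $x$-marginal of the uniform distribution on $K_p$ is
\[
\rho_p(\diff x)=Z_p^{-1}\big(1-|x|^2/s_p^2\big)_+^{k/2}1_K(x)\diff x .
\]
We denote its covariance by $\Sigma_p$. Since $K_0$ is the unit ball, $Z_0$ and $\Sigma_0$ are known and $\rho_0$ can be sampled exactly. At the other end, the factor $(1-|x|^2/s_m^2)^{k/2}$ lies in $[1-\varepsilon/20,1]$ on $K$. Put
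\[
w_p(x)=\bigg(\frac{(1-|x|^2/s_{p-1}^2)_+}{1-|x|^2/s_p^2}\bigg)^{k/2},\qquad f_p=\frac{\diff\rho_{p-1}}{\diff\rho_p}=\frac{Z_p}{Z_{p-1}}\,w_p .
\]

\begin{Lem}[Consecutive phases]\label{lem:phases}
For $1\le p\le m$, the probability $\rho_{p-1}(f_p>2)$ is negligible, and
\[
\big\|\log\big(\Sigma_p^{-1/2}\Sigma_{p-1}\Sigma_p^{-1/2}\big)\big\|_F\le\tfrac12 .
\]
\end{Lem}

\begin{proof}
Write $s=s_p$. As $K$ is star-shaped, $|x|^2/s^2$ is stochastically dominated under $\rho_p$ by a $\mathrm{Beta}(\frac n2,\frac k2+1)$ variable, whose mean is at most $1/11$. In particular, the complement of $D=\{|x|^2\le s^2/2\}$ has $\rho_p$-measure at most $Ce^{-ck}$.

The function $\log w_p$ is radially decreasing, and on $D$ its gradient is at most $Ck\delta/s$. Let $\psi$ agree with $\log w_p$ on $D$ and be extended continuously by a constant outside $D$. The measure $\rho_p$ is $k/s^2$-strongly log-concave. Hence $\psi-\rho_p(\psi)$ is sub-Gaussian with variance parameter $Ck\delta^2=C/\ell^2$.

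The function $w_pe^{-\rho_p(\psi)}$ is at most $e^{\psi-\rho_p(\psi)}$, with equality on $D$. It is therefore within $C/\ell$ of $1$ in $L^2(\rho_p)$, and exceeds $3/2$ with probability at most $e^{-c\ell^2}$. After normalising, we get
\[
\|f_p-1\|_{L^2(\rho_p)}\le C/\ell,\qquad\rho_{p-1}(f_p>2)\le\|f_p\|_{L^2(\rho_p)}\,\rho_p(f_p>2)^{1/2}\le Ce^{-c\ell^2}.
\]

Let $z$ be affine coordinates in which $\rho_p$ is centred with identity covariance. For symmetric $M$ with $\|M\|_F=1$, (F2) gives $\Var_{\rho_p}(z\cdot Mz)\le C\log n$. By Cauchy--Schwarz,
\[
|\rho_{p-1}(z\cdot Mz)-\tr M|\le C\sqrt{\log n}/\ell,\qquad|\rho_{p-1}(z)|\le C/\ell .
\]
Thus $\|\Sigma_p^{-1/2}\Sigma_{p-1}\Sigma_p^{-1/2}-I\|_F\le\frac14$ for large $C_0$, which proves the claim.
\end{proof}

\subsection{Preconditioners, threads and batches}

For $u\ge1$, call a positive definite matrix $E$ \emph{$u$-good for phase $p$} if
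\[
\Sigma_p\preceq4uE\qquad\text{and}\qquad E\preceq6(\Sigma_{p'}+\Sigma_p)\quad\text{for some }p'\le p .
\]

\begin{Lem}[Cost of one step]\label{lem:step}
Given a matrix $E$ that is $u$-good for phase $p$, with $u\le N$, one can implement a kernel $Q_{p,E}$ of accuracy $\eta$ for $\rho_p$. Started from $\rho_p$, it makes $\tO(N\sqrt u)$ queries on average.
\end{Lem}

\begin{proof}
Given $x$, draw $y$ uniformly from the fibre of $K_p$ over $x$. Apply Theorem~\ref{thm:sampling} to the image of $K_p$ under $(x,y)\mapsto(E^{-1/2}x,\sqrt k\,y/s_p)$, and return the $x$-component. A separation query for this image needs at most one query for $K$.

The covariance of $K_p$ is $\diag(\Sigma_p,\gamma I)$, where
\[
\gamma=\frac{\rho_p(s_p^2-|x|^2)}{k+2}\in\Big[\frac{s_p^2}{2k},\frac{s_p^2}k\Big].
\]
The image thus has covariance at most $4uI$, and (F2) allows $\sigma^2=Cu\log N$.

By (F1), $K_p$ contains translates of the covariance ellipsoids of both $K_{p'}$ and $K_p$. By convexity, it contains a translate of half their Minkowski sum. The sum of the two covariance matrices is at least $\frac16\diag(E,s_p^2I/k)$. Hence the image contains a ball of radius $1/5$, and we can take $S=5N$.
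\end{proof}

A preconditioner must be independent of the point to which it is applied. We ensure this by restarting the annealing whenever samples are needed.

Suppose that $E_i$ is $u$-good for phase $i$, for $1\le i\le p$. A \emph{thread} to phase $p$ uses fresh randomness to draw $X_0\sim\rho_0$ and $X_i\sim Q_{i,E_i}(X_{i-1},\cdot)$ for $i\le p$. By Lemma~\ref{lem:phases}, $\rho_{i-1}$ is at most $2\rho_i$ plus a measure of negligible mass. By \eqref{eq:acc}, each step therefore adds only a negligible amount to the total variation error. So the law of $X_i$ is negligibly far from $\rho_i$.

Let $E$ be good for phase $p$, and let $g$ be a fixed function with values in $[0,1]$. By \eqref{eq:acc} and Markov's inequality,
\begin{equation}\label{eq:star}
|Q_{p,E}\,g(X_p)-\rho_p(g)|\ \text{ is negligible, except with negligible probability.}
\end{equation}

A \emph{batch} of size $j$ runs a new thread to phase $p$. It then draws $Y_1,Y_1',\dots,Y_j,Y_j'$ independently from $Q_{p,E}(X_p,\cdot)$ and returns
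\[
\hat\Sigma=\frac1{2j}\sum_{i=1}^j(Y_i-Y_i')(Y_i-Y_i')^\top .
\]

\begin{Lem}[Batches]\label{lem:batch}
Let $M\succeq\Sigma_p$ be fixed before the batch starts, and let $\max\{1,\tr(M^{-1}\Sigma_p)\}\le d\le CN$. If $j=\lceil C\ell^3d\rceil$, then except with negligible probability,
\[
-\tfrac12M\preceq\hat\Sigma-\Sigma_p\preceq\tfrac12M .
\]
\end{Lem}

\begin{proof}
In the coordinates $z$ that make $\rho_p$ isotropic, its support lies in $(N+1)B$, by (F1) applied to $K_p$. Apply \eqref{eq:star} to suitable rescalings of the functions $z_\alpha$ and $z_\alpha z_\beta$. Except with negligible probability, the covariance of $Q_{p,E}(X_p,\cdot)$ lies between $\frac9{10}\Sigma_p$ and $\frac{11}{10}\Sigma_p$.

By (F4), the set $A=\{x:|M^{-1/2}(x-\rho_p(x))|^2>C\ell^2d\}$ has negligible $\rho_p$-measure. By \eqref{eq:star}, we may assume the same for its $Q_{p,E}(X_p,\cdot)$-measure.

Condition on $X_p$, and replace by zero each summand for which $Y_i\in A$ or $Y_i'\in A$. This changes $\hat\Sigma$ only with negligible probability. Since $|z|\le N+1$, it changes the conditional mean of $M^{-1/2}\hat\Sigma M^{-1/2}$ by a negligible amount. After conjugation by $M^{-1/2}$, the summands are i.i.d., positive semidefinite and bounded by $C\ell^2d$. Now apply (F5).
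\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}

\begin{proof}
Let $u$ be the largest power of two not exceeding $\max(1,\varepsilon^2\sqrt N)$.

\textit{Step 1: The preconditioners.} We maintain a base index $p_0$ and a matrix $H$ with $\frac12\Sigma_{p_0}\preceq H\preceq2\Sigma_{p_0}$. Initially $p_0=0$ and $H=E_1=\Sigma_0$. For $1\le w\le u$, an \emph{update at level $w$} runs a batch of size $\lceil C\ell^3N/w\rceil$ and returns $H+\hat\Sigma/w$. In phase $p=1,\dots,m$, do the following.
\begin{enumerate}[(a)]
\item Perform an update at level $u$ using $E_p$, and call the result $E_{p+1}$.
\item If $p-p_0\ge\sqrt{N/u}$ or $p=m$, perform a \emph{reset}. Starting from $E_{p+1}$, carry out updates at levels $u/2,u/4,\dots,1$, each using the matrix returned by the previous one. With the last matrix, run a batch of size $\lceil C\ell^3N\rceil$. Set $H=\hat\Sigma$ and $p_0=p$.
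\end{enumerate}

We check by induction that, except with negligible probability, an update at level $w$ returns a matrix that is $w$-good for phases $p$ and $p+1$. The expression in Lemma~\ref{lem:phases} is the affine-invariant distance on positive definite matrices, and so satisfies the triangle inequality \cite[Chapter 6]{Bha07}. Since $p-p_0\le2\sqrt{N/u}$,
\[
\big\|\log\big(\Sigma_{p_0}^{-1/2}\Sigma_p\Sigma_{p_0}^{-1/2}\big)\big\|_F^2\le N/u .
\]
Thus at most $N/u$ eigenvalues of $\Sigma_{p_0}^{-1}\Sigma_p$ exceed $e$. For $M=\Sigma_p+wH$, it follows that
\[
\tr(M^{-1}\Sigma_p)\le\frac Nu+\frac{2en}w\le\frac{CN}w .
\]
Lemma~\ref{lem:batch} gives
\[
\tfrac12\big(H+\Sigma_p/w\big)\preceq H+\hat\Sigma/w\preceq\tfrac32\big(H+\Sigma_p/w\big).
\]
Hence the returned matrix $E$ satisfies $\Sigma_p\preceq2wE$ and $E\preceq3(\Sigma_{p_0}+\Sigma_p)$. By Lemma~\ref{lem:phases}, consecutive covariances differ by a factor at most $2$, so $E$ is $w$-good for both phases.

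For the last batch of a reset, Lemma~\ref{lem:batch} with $M=\Sigma_p$ restores the condition on $H$. At the end, $\frac12\Sigma_m\preceq H\preceq\frac32\Sigma_m$. The densities of $\rho_m$ and $\pi$ agree within a factor $(1-\varepsilon/20)^{\pm1}$, and so do their covariances. This proves the assertion on $H$.

\textit{Step 2: The estimate.} Run one more thread $X_1,\dots,X_m$. For each $p$, draw $j=\lceil Cm/\varepsilon^2\rceil$ independent points from $Q_{p,E_p}(X_p,\cdot)$. Let $\bar w_p$ and $\bar f_p$ be the averages of $w_p$ and $f_p$ over these points. Return
\[
V=\frac{Z_0}{\prod_p\bar w_p}=\frac{Z_m}{\prod_p\bar f_p}.
\]
By Lemma~\ref{lem:phases}, replacing $f_p$ by $\min(f_p,2)$ changes $\bar f_p$ only with negligible probability, and $1-\rho_p(\min(f_p,2))$ is negligible.

Given the thread, the truncated averages are independent and have variance at most $4/j$. By \eqref{eq:star}, their conditional means differ negligibly from $1$, except with negligible probability. Their product then has conditional mean within $\varepsilon/10$ of $1$ and conditional variance at most $Cm/j$. By Chebyshev's inequality, $|\prod_p\bar f_p-1|\le\varepsilon/4$ with probability at least $0.98$. Since $(1-\varepsilon/20)|K|\le Z_m\le|K|$, this gives the required accuracy.

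\textit{Step 3: The number of queries.} Outside an event of negligible probability, every call of a kernel $Q_{p,E}$ uses a good matrix and starts from a conditional law bounded by $2\rho_p$. Lemma~\ref{lem:step} then bounds its expected cost. There are $m=\tO(\sqrt N)$ phases, $\tO(\sqrt u)$ resets and $\tO(\sqrt N)$ threads. Up to logarithmic factors, the expected costs are:
\begin{align*}
&\text{updates in (a):}&\sqrt N\cdot\frac Nu\cdot N\sqrt u&=N^{5/2}/\sqrt u,\\
&\text{resets:}&\sqrt u\cdot\max_{1\le w\le u}\frac Nw\cdot N\sqrt w&=N^2\sqrt u,\\
&\text{threads:}&\sqrt N\cdot\sqrt N\cdot N\sqrt u&=N^2\sqrt u,\\
&\text{Step 2:}&\sqrt N\cdot\frac{\sqrt N}{\varepsilon^2}\cdot N\sqrt u&=N^2\sqrt u/\varepsilon^2 .
\end{align*}
For our choice of $u$, the sum is $O(N^{9/4}/\varepsilon+N^2/\varepsilon^2)$, and $N=\tO(n)$. We stop the algorithm if it exceeds one hundred times the resulting bound on the expected cost. By Markov's inequality, this adds at most $1/100$ to the failure probability.
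\end{proof}

\end{document}
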